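\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}

\title{Maximal Averages over Self-Similar Cantor Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

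\begin{document}

\begin{abstract}
Let $\mu$ be a homogeneous self-similar measure on the line whose inverse contraction ratio is algebraic and neither Pisot nor Salem. We prove that the maximal operator over all dilates of $\mu$ is bounded on $L^p(\R)$ for all large $p$. The digits, the weights and the centre of dilation are arbitrary, and the dimension may be as small as we like. This settles the differentiation problem for these measures. They include the natural measure on the middle-fifth Cantor set, and on every central Cantor set whose ratio is rational and not of the form $1/n$. Power Fourier decay is not known for these examples and is not used. In its place we use a logarithmic Sobolev inequality of arithmetic origin, together with an incidence bound for dilates of a Cantor measure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and summary of main results}

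Let $\mu$ be a compactly supported probability measure on $\R^d$ and let $\mu_t$ be its image under $y\mapsto ty$. The associated maximal operator is
\[
\cM f(x)=\sup_{t>0}\,\mu_t*|f|(x)=\sup_{t>0}\int|f(x-ty)|\,d\mu(y).
\]
For the sphere, $L^p$ bounds on $\cM$ are due to Stein \cite{Stein} and Bourgain \cite{Bourgain}. Rubio de Francia \cite{RdF} obtained bounds whenever $\widehat\mu$ decays like $|\xi|^{-\beta}$ with $\beta>1/2$. No singular measure on the line decays that fast.

The first singular measures on $\R$ with $\cM$ bounded on some $L^p$, $p<\infty$, were built by \L aba and Pramanik \cite{LP}, in answer to a question of Aversa and Preiss. Shmerkin and Suomala \cite{SS} improved the exponents and reached all dimensions above $1/2$. Both constructions are random at every scale. Whether a \emph{self-similar} Cantor measure differentiates $L^p$ for large $p$ is recorded as an open problem in \cite[\S1.6]{Laba}, where it is traced back to Aversa and Preiss.

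There are several partial results. Hochman \cite{Hochman} proved a dimension gain for sets containing many scaled copies of a Cantor set. \L aba \cite{Laba} bounded $\cM$, with a small loss of derivatives, for Cantor measures with $\Lambda(p)$ digit sets. Brokering Pinilla, Iosevich and Krause \cite{BIK} proved differentiation of $L^2$ by base-$b$ Cantor measures along the scales $t=b^{-k}$. None of these works gives an $L^p$ bound for $\cM$ when $\mu$ is a self-similar Cantor measure.

We prove such a bound for homogeneous self-similar measures with algebraic ratio, outside the Pisot and Salem cases. The proof has three steps.

\medskip
\noindent\textbf{Step 1. Separation.} The arithmetic of the ratio shows that every high frequency is detected by some digit in each sufficiently long block of digits of $\mu$.

\medskip
\noindent\textbf{Step 2. Flattening.} Separation yields a logarithmic Sobolev inequality, so each block of digits improves local integrability by a fixed factor. Hence a single dilate of $\mu$, acting at frequency $2^n$, gains a power of $n$ outside an extremely small set.

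\medskip
\noindent\textbf{Step 3. Counting.} About $2^n$ dilates can be told apart at frequency $2^n$. We show that only $\exp(\log^{O(1)}n)$ of them matter, which is few enough to take a union of the exceptional sets from Step 2.

\subsection{Self-similar measures}

Fix $\theta>1$, a finite set $D\subset\R$ with at least two elements, and a probability vector $(\pi_d)_{d\in D}$ with positive entries. Let $Y_0,Y_1,\dots$ be independent digits with this law. From now on
\begin{equation}\label{eq:mu}
\mu\ \text{ is the law of }\ \sum_{j\ge0}Y_j\theta^{-j}.
\end{equation}
These are the non-atomic self-similar measures of systems $\{x\mapsto x/\theta+d\}_{d\in D}$. We assume no separation condition. The class is closed under translation and reflection, so every centre of dilation is included.

Recall that $\theta$ is Pisot or Salem if it is an algebraic integer all of whose other conjugates have modulus at most $1$.

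\begin{thm}\label{thm:main}
Suppose that $\theta$ is algebraic and neither Pisot nor Salem. Then there is $p_0=p_0(\mu)<\infty$ such that $\cM$ is bounded on $L^p(\R)$ for all $p\ge p_0$.
\end{thm}

\begin{example}
The middle-fifth Cantor set corresponds to $\theta=5/2$ and $D=\{0,3/5\}$. More generally, the theorem applies to every rational $\theta>1$ that is not an integer.
\end{example}

Only one property of $\theta$ enters the proof. Write $\|x\|_\Z$ for the distance from $x$ to $\Z$.

\begin{definition}
We call $\theta$ \emph{separating} if there are $\delta,C_0>0$ with the following property. For every real $\zeta$ with $|\zeta|\ge1$ there is an integer $0\le i\le C_0\log(2|\zeta|)$ such that $\|\zeta\theta^i\|_\Z\ge\delta$.
\end{definition}

\begin{thm}\label{thm:general}
The conclusion of Theorem \ref{thm:main} holds for every separating $\theta$.
\end{thm}

The numbers in Theorem \ref{thm:main} are separating by Lemma \ref{lem:algebraic}, so Theorem \ref{thm:main} follows from Theorem \ref{thm:general}.

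\subsection{Discussion of the method}

For the measures in Theorem \ref{thm:main} the Fourier decay available in general is $|\widehat\mu(\xi)|\ll(\log|\xi|)^{-\alpha}$, with $\alpha$ small. This goes back to Kershner \cite{Kershner} for rational ratios; see Bufetov and Solomyak \cite{BS} and Varj\'u and Yu \cite{VY} for algebraic ones. No power rate is known even for $\theta=5/2$.

Logarithmic decay causes two difficulties. First, the $L^2$ gain $n^{-\alpha}$ at frequency $2^n$ interpolates only to $n^{-2\alpha/p}$ in $L^p$, which is too little to sum over the scales of $t$. Step 2 recovers a gain whose exponent does not depend on $p$. It uses the entropy inequality of Kaimanovich and Vershik \cite{KV} and Gross's method of differentiating $L^q$ norms \cite{Gross}. As a by-product we get the $L^p$-improving property of $\mu$, which for Cantor--Lebesgue measures is a theorem of Christ \cite{Christ}.

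Second, a logarithmic gain cannot absorb a loss of $2^{\eps n}$. Step 3 is related to the projection and Furstenberg theorems for uniformly perfect measures of Orponen and Shmerkin \cite{OS} and of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. Their discretized estimates have a loss of exactly this kind. We prove a different estimate, by a direct martingale argument, with loss $\exp(O(\log^2n))$.

\subsection{Applications}

Let $\mu$ and $p_0$ be as in Theorem \ref{thm:general}, and let $X$ be the support of $\mu$. The first consequence is a differentiation theorem.

\begin{cor}\label{cor:diff}
If $f\in L^{p_0}_{\mathrm{loc}}(\R)$ is Borel, then for almost every $x$,
\[
\lim_{t\to0^+}\int|f(x+ty)-f(x)|\,d\mu(y)=0.
\]
\end{cor}

The second is the analogue for $X$ of the theorem that a union of circles centred on a set of positive area has positive area. The corresponding statement for $\Lambda(p)$ Cantor sets is left open in \cite[\S1.5]{Laba}.

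\begin{cor}\label{cor:union}
Let $A,E\subset\R$ be Borel sets. Suppose that for each $x\in A$ there is $t>0$ with $x+tX\subset E$. Then $|E|\ge c|A|$, where $c>0$ depends only on $\mu$.
\end{cor}

\subsection{Limitations and future directions}

Our theorem does not cover Pisot or Salem numbers $\theta$. In particular it says nothing about the middle-third Cantor measure, since $3$ is not separating. Step 3 holds for every $\theta$, so the obstacle lies in Step 2. That step also uses the convolution structure of $\mu$, which is why we need equal contraction ratios. Finally, our exponent $p_0$ is large. The condition $p\ge1/\dim_HX$ is necessary \cite{SS}, and we do not determine the true range.

\subsection{Organisation of the article}

Section \ref{sec:prelim} fixes notation. Steps 1, 2 and 3 occupy Sections \ref{sec:sep}, \ref{sec:flat} and \ref{sec:count}. Section \ref{sec:proof} combines them and deduces the corollaries.

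\section{Preliminaries}\label{sec:prelim}

\subsection{Factors of the measure}

Rescaling $D$ does not change $\cM$. We therefore assume that $D$ contains two digits $d_0$ and $d_1=d_0+1$.

For integers $0\le k'\le k\le\infty$, let $\mu_t^{k',k}$ be the law of $t\sum Y_j\theta^{-j}$, summed over those $j$ with $2^{-k}<\theta^{-j}\le2^{-k'}$. The numbers $t\theta^{-j}$ that occur are its \emph{steps}. For $t\in[1,2]$ this measure is supported within $O(2^{-k'})$ of the origin.

Given an integer $P\ge2$, we also write $\mu=\mu'*\nu$. Here $\nu$ collects the terms of \eqref{eq:mu} with $P\mid j$, and $\mu'$ collects the others. We choose $P$ in Section \ref{sec:count}.

\subsection{Weights and local norms}

Fix an even probability density $w$ with $w(v)\asymp(1+|v|)^{-2}$ and $\widehat w$ supported in $[-1,1]$. The average of the translates of $(\sin\pi v/\pi v)^2$ by $\pm1/4$ is an example. Put $w_k(v)=2^kw(2^kv)$, so that
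\begin{equation}\label{eq:w}
w_k(x+v)\ll(1+2^k|v|)^2\,w_k(x).
\end{equation}
A function $g\ge0$ is \emph{$k$-regular} if $g(x+v)\ll g(x)$ whenever $|v|\le2^{-k}$. By \eqref{eq:w}, any convolution $w_k*g$ with $g\geq0$ is $k$-regular, and so is any fixed power of it. A $k$-regular function satisfies $g\ll w_n*g$ for all $n\ge k$.

If $f$ is bounded and has spectrum in $[-2^{k+1},2^{k+1}]$, then $f$ is reproduced by a Schwartz kernel at scale $2^{-k}$. Hence
\begin{equation}\label{eq:bernstein}
|f|+2^{-k}|f'|\ll w_k*|f|.
\end{equation}

We use the uniformly local norms
\[
\|f\|_{s,k}=\sup_x\Big(2^k\int_x^{x+2^{-k}}|f|^s\Big)^{1/s}.
\]
Convolution with a probability measure does not increase them. Also $\|f\|_{s,k'}\le\|f\|_{s,k}$ for $k'\le k$, and $w_k*|f|^s\ll\|f\|_{s,k}^s$.

\subsection{Frequency projections}

Let $S_n$ be the multiplier $\varphi(2^{-n}\xi)$, where $\varphi$ is smooth, equals $1$ on $[-1,1]$, and is supported in $[-2,2]$. Put $\Delta_n=S_n-S_{n-1}$, and $\Delta_\cI=\sum_{n\in\cI}\Delta_n$ for a finite interval of integers $\cI$. The kernel of $\Delta_\cI$ has $L^1$ norm $O(1)$. If $\min\cI\ge k+\ell$ with $\ell\geq1$, then
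\begin{equation}\label{eq:tail}
\text{the kernel of $\Delta_\cI$ is }O(2^{-\ell}w_k(v))\text{ for }|v|\ge2^{-k}.
\end{equation}

\subsection{Notational convention}

We write $\tau_uf=f(\cdot-u)$ and $e(x)=e^{2\pi ix}$. The symbols $\ll$, $\asymp$, $O(\cdot)$ and the letters $c,C$ involve positive constants that depend only on $\mu$ and on the exponent $p$. The exponents $\alpha$ and $\kappa$ introduced below depend only on $\mu$.

\section{Separation}\label{sec:sep}

The following lemma is a version of a classical argument of Pisot and Salem; compare \cite[Proposition 5.5]{BS}. We include the proof.

\begin{lem}\label{lem:algebraic}
If $\theta>1$ is algebraic and neither Pisot nor Salem, then $\theta$ is separating.
\end{lem}

\begin{proof}
Let $\sum_{l=0}^ma_lx^l\in\Z[x]$ be the minimal polynomial of $\theta$, with roots $\theta_1=\theta,\theta_2,\dots,\theta_m$. Suppose that $|\zeta|\ge1$ and that there are integers $N_i$ with $|\zeta\theta^i-N_i|<\delta$ for $0\le i\le M+m$. We show that $M\ll\log(2|\zeta|)$ if $\delta$ is small.

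If $\delta\sum|a_l|<1$, then $\sum_la_lN_{i+l}=0$ for $0\le i\le M$. The map $\beta\mapsto(\operatorname{Tr}\beta\theta^l)_{0\le l<m}$ is a linear bijection from $\Q(\theta)$ to $\Q^m$. Hence there is $\beta\in\Q(\theta)$ with $N_i=\operatorname{Tr}\beta\theta^i$ for all $0\le i\le M+m$. The preimage of $\Z^m$ under this map is finitely generated. So there is an integer $q_0\ge1$, depending only on $\theta$, such that $q_0\beta\theta^i$ is an algebraic integer for $0\le i\le M$.

Let $\beta_r$ be the conjugates of $\beta$. Then
\[
N_i-\zeta\theta^i=(\beta_1-\zeta)\theta^i+\sum_{r\ge2}\beta_r\theta_r^i .
\]
Inverting a Vandermonde matrix gives $|\beta_1-\zeta|\ll\delta$, and $|\beta_r\theta_r^i|\ll\delta$ for $r\ge2$ and $0\le i\le M$. For small $\delta$ it follows that $\beta\ne0$. The absolute value $\mathcal N$ of the norm of $q_0\beta$ is then a positive integer, and $\mathcal N\ll|\zeta|$.

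If $|\theta_r|>1$ for some $r\ge2$, then $1\le\mathcal N\ll|\zeta||\theta_r|^{-M}$. Otherwise $\theta$ is not an algebraic integer, so it has negative valuation at some prime ideal $\mathfrak p$. Then $\mathfrak p^M$ divides $q_0\beta$, and $2^M\le\mathcal N\ll|\zeta|$. In both cases $M\ll\log(2|\zeta|)$.
\end{proof}

From now on $\theta$ is separating. Decreasing $\delta$, we assume that $\delta\le1/(2\theta^2)$. We say that finitely many reals $v_j$ \emph{separate} $[2^k,2^n]$ if
\[
\max_j\|\xi v_j\|_\Z\ge\delta\qquad\text{whenever }2^k\le|\xi|\le2^n.
\]

\begin{lem}\label{lem:sep}
There are an integer $K\ge2$ and $\alpha\in(0,1)$ such that the following hold for all $t\in[1,2]$.
\begin{enumerate}
\item[(a)] If $0\le k'\le k<n$ and $n-k'\ge K(n-k)$, then the steps of $\mu_t^{k',k}$ separate $[2^k,2^n]$.
\item[(b)] If $k\ge0$, $\ell\ge1$ and $|\xi|\ge2^{k+\ell-1}$, then $|\widehat{\mu_t^{k,\infty}}(\xi)|\ll\ell^{-\alpha}$.
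\item[(c)] For each $n$, finitely many of the steps of $\mu_t'$ separate $[1,2^n]$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $j_0$ be the largest index with $\theta^{-j_0}>2^{-k}$ and put $\zeta=\xi t\theta^{-j_0}$. Then $1\le|\zeta|\le2\theta\cdot2^{n-k}$, so $\|\zeta\theta^i\|_\Z\ge\delta$ for some $0\le i\ll n-k$. If $K$ is large, then $\theta^{i-j_0}\le\theta^{i+1}2^{-k}\le2^{-k'}$. Thus $t\theta^{i-j_0}$ is a step of $\mu_t^{k',k}$.

(b) Choose $j_0$ so that $\zeta=\xi t\theta^{-j_0}$ satisfies $1\le|\zeta|<\theta$. For $0\le i\le c\ell-C$, the number $t\theta^{i-j_0}$ is a step of $\mu_t^{k,\infty}$. Apply the definition of a separating number to $\zeta\theta^b$, $b\ge1$. It shows that each interval $[b,Cb]$ contains an $i$ with $\|\zeta\theta^i\|_\Z\ge\delta$. So for large $\ell$ there are $\gg\log\ell$ such steps. Since $d_1-d_0=1$, each contributes a factor of modulus at most $1-c\delta^2$ to the Fourier transform.

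(c) The numbers $|\xi|t\theta^{-j}$ with $P\nmid j$ start at or above $1/\theta$ and decrease to $0$ by factors of at most $\theta^2$. One of them therefore lies in $[1/(2\theta^2),1/2]$, and its index is $O(n+1)$.
\end{proof}

\section{Flattening}\label{sec:flat}

\subsection{A logarithmic Sobolev inequality}

Write $\Ent F=\int F\log F$. The next lemma controls the part of the entropy of $F$ that lives below the scale $2^{-k}$. Its constant does not depend on the number of steps.

\begin{lem}\label{lem:LSI}
Suppose that $v_1,\dots,v_M$ separate $[2^k,2^n]$. Let $F>0$ be bounded and $n$-regular, with $x^2F(x)$ bounded. Then
\[
\Ent F-\Ent(w_k*F)\ll\int F+\sum_j\big\|\sqrt F-\tau_{v_j}\sqrt F\big\|_2^2 .
\]
\end{lem}

\begin{proof}
We may assume that $\int F=1$. Let $Z,W_k,W_n$ be independent random variables with densities $F,w_k,w_n$, and let $h$ denote differential entropy. We must bound $h(Z+W_k)-h(Z)$. All the entropies below are finite because of the decay of $F$.

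We first note the following. If $Z'$ is independent of $W_k$ and its density $G$ satisfies $G\ll w_k*G$, then
\begin{equation}\label{eq:smooth}
h(Z'+W_k)-h(Z')=\int w_k(v)\,\KL(\tau_vG\,\|\,w_k*G)\,dv\ll1.
\end{equation}
Indeed $\tau_vG\ll(1+2^k|v|)^2\,w_k*G$ by \eqref{eq:w}. The same holds with $n$ in place of $k$.

Fix a smooth real function $\chi$ on $\R/\Z$, supported in $\{\|x\|_\Z<\delta/2\}$, with $\|\chi\|_2=1$. Let $V_1,\dots,V_M$ be independent integer random variables, independent of the previous ones, that take the value $m$ with probability $\rho_m=|\widehat\chi(m)|^2$. The $\rho_m$ decay rapidly, and $\E\,e(xV_j)=0$ when $\|x\|_\Z\ge\delta$. Put $V=\sum_jV_jv_j$.

The characteristic function of $V$ vanishes for $2^k\le|\xi|\le2^n$, and that of $W_n$ vanishes for $|\xi|\ge2^n$. So the density of $Z+W_n+V$ has spectrum in $[-2^k,2^k]$, and \eqref{eq:smooth} applies to it by \eqref{eq:bernstein}. We also use the inequality $h(A+B+C)-h(A+B)\le h(A+C)-h(A)$ for independent variables \cite{KV}. We obtain
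\begin{align*}
h(Z+W_k)&\le h(Z+W_n+V+W_k)\le h(Z+W_n+V)+O(1)\\
&\le h(Z+W_n)+\sum_j\big(h(Z+V_jv_j)-h(Z)\big)+O(1).
\end{align*}
Since $F$ is $n$-regular, \eqref{eq:smooth} gives $h(Z+W_n)\le h(Z)+O(1)$.

Now fix $j$, and put $F_m=\tau_{mv_j}F$ and $\overline F=\sum\rho_mF_m$. The $j$th summand above equals $\sum_m\rho_m\KL(F_m\|\overline F)$. We have $F_m/\overline F\le1/\rho_m$ and
\[
r\log r-r+1\ll\log(2+r)\,(\sqrt r-1)^2\qquad(r\ge0).
\]
Hence $\KL(F_m\|\overline F)\ll\log(2+1/\rho_m)\|\sqrt{F_m}-\sqrt{\overline F}\|_2^2$. By convexity of $b\mapsto(\sqrt a-\sqrt b)^2$ and the triangle inequality,
\[
\big\|\sqrt{F_m}-\sqrt{\overline F}\big\|_2^2\le\sum_{m'}\rho_{m'}(m-m')^2\,\big\|\sqrt F-\tau_{v_j}\sqrt F\big\|_2^2 .
\]
The sum $\sum_m\rho_m(1+m^2)\log(2+1/\rho_m)$ converges, so the lemma follows.
\end{proof}

\subsection{Hypercontractivity for one block of digits}

\begin{prop}\label{prop:hyper}
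There is $\kappa\in(1,3/2]$ with the following property. Suppose that $v_1,\dots,v_M$ separate $[2^k,2^n]$, and let $\beta$ be the law of $\sum Y_jv_j$. If $f\ge0$ is bounded and compactly supported and $\|f\|_{2,k}\le1$, then
\[
\int(\beta*w_n*f)^{2\kappa}\ll\int f^2 .
\]
\end{prop}

\begin{proof}
Assume $f\neq0$, and let $\sigma$ be the law of a digit. Fix $y_1,\dots,y_M\in D$. For $z\in[0,1]$, let $\beta_z$ be the law of $\sum Y_j'v_j$, where the $Y_j'$ are independent with laws $(1-z)\delta_{y_j}+z\sigma$. Averaging $\beta_z$ over $(y_j)\sim\sigma^{\otimes M}$ gives $\beta$. So it suffices to prove the bound for $\beta_{z_0}$, for one small constant $z_0>0$, uniformly in $(y_j)$.

Put $u=u_z=\beta_z*w_n*f$. This function is positive, bounded and $n$-regular, it decays like $x^{-2}$, and $\|u\|_{2,k}\le1$. Let $q\in[2,3]$ and $F=u^q$.

\smallskip
\emph{The derivative in $z$.} Fix $j$, and let $\phi$ be $u$ with the $j$th convolution factor removed. Put $b_d=\tau_{dv_j}\phi$, $a=b_{y_j}$ and $b=\sum\pi_db_d$, so that $u=(1-z)a+zb$. Define
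\[
\mathcal E_j=\sum_{d\in D}\int\big(a^{q/2}-b_d^{q/2}\big)^2 .
\]
Since $\int b_d^q=\int a^q$, the contribution of the $j$th factor to $q\int u^{q-1}\partial_zu$ is
\[
q\int u^{q-1}(b-a)=-\sum_d\pi_d\int\big(b_d^q-a^q-qa^{q-1}(b_d-a)\big)+q\int(u^{q-1}-a^{q-1})(b-a).
\]
For $a,b\ge0$ and $q\in[2,3]$ we have
\[
b^q-a^q-qa^{q-1}(b-a)\asymp(a-b)^2(a+b)^{q-2}\asymp(a^{q/2}-b^{q/2})^2 .
\]
Also $b$ lies between $\min_db_d$ and $\max_db_d$. So the first term on the right is at most $-c\,\mathcal E_j$, and the second is $O(z\mathcal E_j)$. Fix $z_0$ so small that
\begin{equation}\label{eq:diss}
q\int u^{q-1}\partial_zu\le-c\sum_j\mathcal E_j\qquad(0\le z\le z_0).
\end{equation}

\emph{The derivative in $q$.} The function $u$ also lies between $\min_d b_d$ and $\max_d b_d$, so $\|u^{q/2}-a^{q/2}\|_2^2\le\mathcal E_j$. Moreover $\|a^{q/2}-\tau_{v_j}a^{q/2}\|_2=\|b_{d_0}^{q/2}-b_{d_1}^{q/2}\|_2$. Hence $\|\sqrt F-\tau_{v_j}\sqrt F\|_2^2\ll\mathcal E_j$.

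Put $A=w_k*F$. Jensen's inequality and the bound $w_k*u^2\le C$ give
\[
A^{-1}\,w_k*(F\log u^{2-q})\le\log\frac{w_k*u^2}{A}\le\log\frac CA .
\]
Multiplying by $A$ and integrating, we get $\Ent A\le(q-2)\int F\log u+C\int F$. Since $\Ent F=q\int F\log u$, Lemma \ref{lem:LSI} gives
\begin{equation}\label{eq:ent}
2\int F\log u\le\Ent F-\Ent A+C\int F\le C\sum_j\mathcal E_j+C\int F .
\end{equation}

\emph{Conclusion.} Let $q(z)=2+2(\kappa-1)z/z_0$ and $N(z)=\int u_z^{q(z)}$. If $\kappa$ is close enough to $1$, then \eqref{eq:diss} and \eqref{eq:ent} give $N'\le CN$ on $[0,z_0]$. As $N(0)\le\int f^2$, the proposition follows.
\end{proof}

\begin{cor}\label{cor:hyper}
Let $t\in[1,2]$ and $s\ge2$. The following hold with $C$ independent of $s$.
\begin{enumerate}
\item[(a)] $\|\mu_t'*f\|_{\kappa s}\le C\|f\|_s$, and the same holds for $\mu_t$.
\item[(b)] If $0\le k'\le k<n$ and $n-k'\ge K(n-k)$, then for bounded $f\ge0$,
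\[
\|\mu_t^{k',k}*w_n*f\|_{\kappa s,k'}\le C\|f\|_{s,k}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
For a probability measure $\beta$ and $f\ge0$ we have $(\beta*f)^{s/2}\le\beta*f^{s/2}$. So it is enough to treat $s=2$.

For (a), note that $\|f\|_{2,0}\le\|f\|_2$. Apply Proposition \ref{prop:hyper} with $k=0$ to the steps from Lemma \ref{lem:sep}(c), convolve with the remaining factors, and let $n\to\infty$.

For (b), assume $\|f\|_{2,k}\le1$ and let $R$ be an interval of length $2^{-k'}$. Let $f_1$ be the restriction of $f$ to a large fixed dilate of $R$. Then $\int f_1^2\ll|R|$, and Proposition \ref{prop:hyper} with Lemma \ref{lem:sep}(a) handles $f_1$. Since $w_n(v)\ll w_{k'}(v)$ for $|v|\ge2^{-k'}$, the contribution of $f-f_1$ on $R$ is $\ll\sup w_{k'}*f\ll1$.
\end{proof}

\subsection{Iteration}

Chaining $m$ blocks turns Fourier decay into an $L^s$ bound with $s$ exponentially large in $m$, with no loss in the exponent $\alpha$.

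\begin{prop}\label{prop:flat}
Let $t\in[1,2]$, $\ell,m\ge1$ and $s=2\kappa^m$. Let $0\le k'\le k\le n-\ell$ satisfy $n-k'=K^m(n-k)$, and let $\cI\subset[k+\ell,n]$. Let $G\ge0$ be constant on each dyadic interval $R$ of length $2^{-k'}$. Suppose that $f$ is bounded and that $\|f\one_R\|_{2,k}\le G|_R$ for every such $R$. Then, for every such $R$,
\[
\Big(\frac1{|R|}\int_R\big|\mu_t^{k',\infty}*\Delta_\cI f\big|^s\Big)^{1/s}\le C^m\ell^{-\alpha}\inf_R\,w_{k'}*G .
\]
\end{prop}

\begin{proof}
Put $u=\mu_t^{k,\infty}*\Delta_\cI f$. We claim that $\|u\|_{2,k}\ll\ell^{-\alpha}\|f\|_{2,k}$. Given an interval of length $2^{-k}$, split $f$ into its parts inside and outside a large fixed dilate of that interval. The first part is handled by Plancherel's theorem and Lemma \ref{lem:sep}(b). By \eqref{eq:tail}, the second contributes $O(2^{-\ell}\|f\|_{2,k})$ pointwise. This proves the claim.

By \eqref{eq:bernstein} we have $|u|\le C^mw_n^{*m}*|u|$. Factor $\mu_t^{k',k}$ into $m$ blocks at the levels $n-K^i(n-k)$, $0\le i\le m$, and attach one copy of $w_n$ to each block. Applying Corollary \ref{cor:hyper}(b) $m$ times gives
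\[
\|\mu_t^{k',\infty}*\Delta_\cI f\|_{s,k'}\le C^m\ell^{-\alpha}\|f\|_{2,k}.
\]
Apply this to the part of $f$ inside a large fixed dilate of $R$. That part has $\|\cdot\|_{2,k}$-norm $\ll\inf_Rw_{k'}*G$. By \eqref{eq:tail}, the rest of $f$ contributes $\ll2^{-\ell}w_{k'}*|f|\ll2^{-\ell}\inf_Rw_{k'}*G$ on $R$.
\end{proof}

\section{Counting dilates}\label{sec:count}

This section makes no use of the arithmetic of $\theta$. Put $\cT_n=[1,2)\cap2^{-n}\Z$.

\begin{prop}\label{prop:count}
There are $P\ge2$ and $p_1\ge4$ such that the following holds for $p\ge p_1$ and $n\ge2$. Let $f\in L^p$ have spectrum in $\{2^{n-1}\le|\xi|\le2^{n+1}\}$, and put $g=(w_n*|f|^2)^{1/2}$. Then there are functions $E_t\ge0$, $t\in\cT_n$, such that
\begin{equation}\label{eq:count1}
|\mu_{t'}*f|\ll n^{-3}\,\mu_t*g+\mu_t'*E_t\qquad\text{whenever }t\le t'<t+2^{-n},
\end{equation}
and
\begin{equation}\label{eq:count2}
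\sum_{t\in\cT_n}\|E_t\|_p^p\le\exp(C\log^2n)\,\|f\|_p^p .
\end{equation}
\end{prop}

\subsection{Sketch of the proof}

Think of $\nu_t*f(x)$ as an average of $f(z)$ along the line $z=x-ty$ in the $(y,z)$-plane, and take the average one digit at a time. Two lines through a common point drift apart by a fraction of a wavelength at some digit. At that digit they cannot both be averaged without loss. So through a given point there is essentially one line that never loses, and few lines that lose rarely. To make this precise we attach to each line a quantity $\Theta$ that records two kinds of loss: cancellation between the terms of an average, and imbalance between their sizes.

\subsection{The martingale}

Let $B=\theta^P$. Until $P$ has been chosen, implied constants do not depend on it. We assume that $B\ge2$ and $f\ne0$.

Rescale by $2^n$, so that $f$ has spectrum in $\{1/2\le|\xi|\le2\}$. The rescaled $\nu$ is the law of $Z^{(N)}$, where
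\[
Z^{(a)}=\sum_{i<a}Z_ir_i,\qquad r_i=r_0B^i,\qquad 1\le r_0<B,\qquad r_{N-1}=2^n,
\]
and the $Z_i$ are independent digits. Note that $N\le n+1$ and $|Z^{(a)}|\ll r_{a-1}$.

Let $\|\cdot\|$ be the norm of the Hilbert space $L^2(w(v)\,dv)$. Then $g(z)=\|f(z+\cdot)\|$. By \eqref{eq:w} we have $\|\tau_u\phi\|\ll(1+|u|)\|\phi\|$. Let $\phi$ be bounded with spectrum in $\{1/2\le|\xi|\le2\}$. By \eqref{eq:bernstein}, for $|u|\ll1$,
\begin{equation}\label{eq:H1}
|\phi(u)|\ll\|\phi\|,\qquad\|\tau_u\phi\|\asymp\|\phi\|,\qquad\|\tau_u\phi-\phi\|\ll|u|\,\|\phi\| .
\end{equation}
We also have a lower bound:
\begin{equation}\label{eq:H2}
\|\tau_u\phi-\lambda\phi\|\gg|u|\,\|\phi\|\qquad(|u|\le1/16,\ \lambda\in\R).
\end{equation}
To see this, let $\chi$ be a smooth cutoff equal to $1$ on $\{1/2\le|\xi|\le2\}$ and supported in $\{1/4\le|\xi|\le4\}$. On the support of $\chi$, the function $e(-u\xi)-\lambda$ has imaginary part of size $\gg|u|$, and its first three derivatives are $O(|u|)$. So the multiplier $u\chi(\xi)/(e(-u\xi)-\lambda)$ has kernel $O((1+|v|)^{-3})$ and is bounded for $\|\cdot\|$. It maps $\tau_u\phi-\lambda\phi$ to $u\phi$, which proves \eqref{eq:H2}.

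For $0\le a\le N$ define
\[
h_a(x,t)=\E\,f(x-tZ^{(a)}+\cdot)\in L^2(w),\qquad M_a(x,t)=\E\,g(x-tZ^{(a)})>0 .
\]
When $a,x,t$ are understood we write $x_d=x-tdr_a$. Then $h_{a+1}(x,t)=\sum\pi_dh_a(x_d,t)$, and likewise for $M_{a+1}$. Put $\Psi_0=M_0$ and
\[
\Psi_{a+1}(x,t)=\tfrac12\|h_{a+1}(x,t)\|+\tfrac12\overline\Psi_a(x,t),\qquad\overline\Psi_a(x,t)=\sum_d\pi_d\Psi_a(x_d,t).
\]
By induction, $\Psi_a>0$ and $\|h_a\|\le\Psi_a$. Consequently $\Psi_{a+1}\le\overline\Psi_a\le2\Psi_{a+1}$. The purpose of $\Psi_a$ is to control the dependence of $h_a$ on $t$.

\begin{lem}\label{lem:slope}
There is $C_1$, independent of $B$, such that if $B$ is large and $|s|r_{a-1}\le1$, then
\[
\|h_a(x,t+s)-h_a(x,t)\|\le C_1|s|r_{a-1}\Psi_a(x,t).
\]
\end{lem}

\begin{proof}
For $a=0$ this follows from \eqref{eq:H1}. Suppose that it holds for $a$, and let $|s|r_a\le1$. We have
\[
h_{a+1}(x,t+s)=\sum_d\pi_d\,\tau_{sdr_a}h_a(x_d,t+s).
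\]
By \eqref{eq:H1} and the inductive hypothesis, this differs from $h_{a+1}(x,t)$ by at most
\[
C(|s|r_a+C_1|s|r_{a-1})\overline\Psi_a\le2C(1+C_1/B)\,|s|r_a\Psi_{a+1}.
\]
Take $C_1\ge4C$ and $B\ge C_1$.
\end{proof}

\subsection{Two lines through a point}

Let $\eps>0$. For given $(x,t)$ and $a$, put $\psi_d=\Psi_a(x_d,t)/\overline\Psi_a(x,t)$ and $H=\sum\pi_d\psi_d\log\psi_d\ge0$. We say that $(x,t)$ is \emph{coherent} at level $a$ if $\Psi_{a+1}\ge(1-\eps)\overline\Psi_a$, and \emph{balanced} at level $a$ if $H\le\eps$.

\begin{lem}\label{lem:twolines}
If $P$ is large, and then $\eps$ is small, the following holds. Suppose that
\[
\frac1{32B}\le|t'-t|\,r_a\le\frac1{16},\qquad x'-x=(t'-t)y,
\]
where $y$ is in the support of $Z^{(a+1)}$. If $(x,t)$ is coherent and balanced at level $a$, then $(x',t')$ is not coherent at level $a$.
\end{lem}

\begin{proof}
Normalise so that $\overline\Psi_a(x,t)=1$. Put $s=t'-t$, $\Phi_d=h_a(x_d,t)$ and $\Phi=\sum\pi_d\Phi_d$. Balance and Pinsker's inequality give $\|\Phi_d\|\le\psi_d=1+O(\eps^{1/2})$. Coherence gives $\|\Phi\|\ge1-2\eps$. Therefore
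\[
\sum_d\pi_d\|\Phi_d-\Phi\|^2=\sum_d\pi_d\|\Phi_d\|^2-\|\Phi\|^2\ll\eps^{1/2}.
\]
Let $\Phi_d'=h_a(x'-t'dr_a,t')$ be the corresponding vectors for the second line. Then $\Phi_d'=\tau_{u_d}h_a(x_d,t')$, where $u_d=x-x'+sdr_a=O(1)$. By Lemma \ref{lem:slope},
\begin{equation}\label{eq:close}
\|\Phi_d'-\tau_{u_d}\Phi\|\ll\eps^{1/4}+|s|r_a/B .
\end{equation}
In particular $\|\Phi_d'\|\asymp1$.

Suppose that $(x',t')$ is coherent. Then $\|\sum\pi_d\Phi_d'\|\ge(1-2\eps)\sum\pi_d\|\Phi_d'\|$. Squaring shows that the unit vectors $\Phi_d'/\|\Phi_d'\|$ are within $O(\eps^{1/2})$ of one another. So $\|\Phi_{d_1}'-\lambda\Phi_{d_0}'\|\ll\eps^{1/2}$ for some real $\lambda\asymp1$. Since $u_{d_1}-u_{d_0}=sr_a$, it follows from \eqref{eq:H2} and \eqref{eq:close} that
\[
|s|r_a\ll\|\tau_{sr_a}\Phi-\lambda\Phi\|\ll\eps^{1/4}+|s|r_a/B .
\]
As $|s|r_a\ge1/(32B)$, this is false if $B$ is large and $\eps$ is small in terms of $B$.
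\end{proof}

We now fix $P$ and $\eps$ as in the lemma, and allow constants to depend on them.

\subsection{Proof of Proposition \ref{prop:count}}

Choose $p_1\ge4$ so that $(B+1)e^{-\eps(p_1-1)}\le1$. For $p\ge p_1$ put
\[
q=p+\eps^{-1}\log n,\qquad\Theta_a=\Psi_a^{p+q}M_a^{-q}.
\]
Define $\gamma_a(x,t)$ to be $1$ if $(x,t)$ is coherent and balanced at level $a$, to be $e^{-\eps(p-1)}$ if it is coherent but not balanced, and to be $(1-\eps)^q$ if it is not coherent. We claim that
\begin{equation}\label{eq:step}
\Theta_{a+1}(x,t)\le\gamma_a(x,t)\sum_d\pi_d\Theta_a(x_d,t).
\end{equation}
Let $\omega=(p+q)/(1+q)$, so that $\Psi_a^\omega=\Theta_a^{1/(1+q)}M_a^{q/(1+q)}$. H\"older's inequality gives
\[
\Big(\overline\Psi_a^{\,\omega}\sum_d\pi_d\psi_d^\omega\Big)^{1+q}\le M_{a+1}^q\sum_d\pi_d\Theta_a(x_d,t).
\]
By Jensen's inequality $\sum\pi_d\psi_d^\omega\ge e^{(\omega-1)H}$, and $(1+q)(\omega-1)=p-1$. Hence
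\[
\Theta_{a+1}(x,t)\le\big(\Psi_{a+1}/\overline\Psi_a\big)^{p+q}e^{-(p-1)H}\sum_d\pi_d\Theta_a(x_d,t),
\]
which implies \eqref{eq:step}.

Iterate \eqref{eq:step}, integrate in $x$, and substitute $z=x-tZ^{(N)}$. Since $g$ is $0$-regular and $|Z^{(0)}|\ll1$, we have $\Theta_0(z+tZ^{(0)},t)\ll g(z)^p$. This gives
\begin{equation}\label{eq:iterated}
\sum_{t\in\cT_n}\int\Theta_N(x,t)\,dx\ll\int g(z)^p\;\E\sum_{t\in\cT_n}\prod_{a=0}^{N-1}\gamma_a\big(z+tZ^{(a+1)},t\big)\,dz .
\end{equation}

We show that the inner sum over $t$ is $O(1)$ for every $z$ and every choice of digits. Abbreviate the factors to $\gamma_a(t)$. Put $\ell_a=1/(16r_a)$ and
\[
\Sigma_a=\sup_{|I|=\ell_a}\ \sum_{t\in\cT_n\cap I}\ \prod_{i=a}^{N-1}\gamma_i(t),
\]
where $I$ ranges over intervals. Since $\ell_N<2^{-n}$, we have $\Sigma_N\le1$. An interval $I$ of length $\ell_a$ is covered by at most $B+1$ intervals of length $\ell_{a+1}$. There are two cases.
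\begin{itemize}
\item No $t\in\cT_n\cap I$ is both coherent and balanced at level $a$. Then $\gamma_a\le1/(B+1)$ on $\cT_n\cap I$, so the sum over $I$ is at most $\Sigma_{a+1}$.
\item Some $t_0\in\cT_n\cap I$ is coherent and balanced at level $a$. By Lemma \ref{lem:twolines}, every $t\in\cT_n\cap I$ with $|t-t_0|\ge\ell_{a+1}/2$ has $\gamma_a(t)=(1-\eps)^q\le1/((B+1)n)$. The remaining $t$ lie in one interval of length $\ell_{a+1}$. So the sum over $I$ is at most $(1+1/n)\Sigma_{a+1}$.
\end{itemize}
Thus $\Sigma_0\le(1+1/n)^{n+1}\ll1$. As $\ell_0\gg1$, the right side of \eqref{eq:iterated} is $\ll\|g\|_p^p\le\|f\|_p^p$.

Let $E_t$ equal $\Psi_N(\cdot,t)$ where $\Psi_N>n^{-3}M_N$, and $0$ elsewhere. Then $E_t^p\le n^{3q}\Theta_N(\cdot,t)$, which gives \eqref{eq:count2}. Finally, let $|t'-t|\le2^{-n}$ and $|u|\ll1$. By \eqref{eq:H1} and Lemma \ref{lem:slope},
\[
|\nu_{t'}*f(x+u)|\ll\|h_N(x,t')\|\ll\Psi_N(x,t)\le n^{-3}\nu_t*g(x)+E_t(x).
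\]
For $y$ in the support of the rescaled $\mu'$ we have $|(t'-t)y|\ll1$. So averaging over $\mu'$ and undoing the rescaling gives \eqref{eq:count1}. \qed

\section{The maximal theorem: Proof of Theorem \ref{thm:general}}\label{sec:proof}

Fix a finite $p\ge p_0:=\max\{p_1,4/\alpha\}$. For $N\ge0$, let $\cC(N)\geq1$ be the least constant such that
\[
\Big\|\sup_{1\le t<2}\mu_t*w_N*g\Big\|_p\le\cC(N)\|g\|_p\qquad\text{for all }g\ge0 .
\]
It is finite, because $\mu_t*w_N\le C_Nw$ for some constant $C_N$. For every $k$-regular $g$ with $k\le N$,
\begin{equation}\label{eq:apriori}
\Big\|\sup_{1\le t<2}\mu_t*g\Big\|_p\ll\cC(N)\|g\|_p .
\end{equation}
The main estimate bounds a block of high frequencies by a small multiple of $\cC(N)$.

\begin{prop}\label{prop:block}
If $L$ is sufficiently large, $L\le L'<2L$ and $L'\le N$, then
\[
\Big\|\sup_{1\le t<2}|\mu_t*\Delta_{[L,L']}f|\Big\|_p\ll L^{-\alpha/2}\,\cC(N)\,\|f\|_p .
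\]
\end{prop}

If $f$ is supported in $[0,1]$, then by \eqref{eq:tail} the supremum is $O(2^{-L}w*|f|)$ outside a fixed bounded interval $U$. Decomposing a general $f$ over unit intervals, we see that it suffices to bound the $L^p(U)$ norm in the case
\begin{equation}\label{eq:norm}
f\text{ is bounded},\qquad\operatorname{supp}f\subset[0,1],\qquad\|f\|_p=1 .
\end{equation}
We assume \eqref{eq:norm} in the next two subsections.

\subsection{Small families of dilates}

Let $m=\lceil C\log\log L\rceil$, with $C$ so large that
\[
s:=2\kappa^m\ge\log^4L,\qquad 2^{2^m}\ge\exp(\log^4L).
\]
Put $\ell=\lfloor L/(2K^{m^2})\rfloor$. Then $\ell=L^{1-o(1)}$ as $L\to\infty$.

\begin{lem}\label{lem:small}
Let $L\le a\le N$. Let $\cF$ be a set of at most $\exp(2\log^3L)$ pairs $(t,\cI)$, where $t\in[1,2)$ and $\cI\subset[a,a+\ell)$ is an interval of integers. Then
\[
\Big\|\max_{(t,\cI)\in\cF}|\mu_t*\Delta_\cI f|\Big\|_p\ll L^{-2\alpha/3}\,\cC(N).
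\]
\end{lem}

\begin{proof}
We first split $f$ into pieces to which Proposition \ref{prop:flat} applies. Put $n=a+\ell$ and $k_j=n-2\ell K^{mj}$ for $0\le j\le m$. Then $0\le k_m<\dots<k_0=a-\ell$. For $1\le j\le m$, let $G_j(x)^p$ be the mean of $|f|^p$ over the dyadic interval of length $2^{-k_j}$ containing $x$, and let $\Lambda_j=2^{2^j}$. Note that $\|G_j\|_p=1$. Let $f_j$ be the restriction of $f$ to the set where $j$ is the least index with $|f|\le\Lambda_jG_j$. Let $f_*=f-\sum_jf_j$.

\smallskip
\emph{The pieces $f_j$.} We claim that for each dyadic $R$ of length $2^{-k_j}$,
\begin{equation}\label{eq:piece}
\|f_j\one_R\|_{2,k_{j-1}}\le4\,G_j|_R .
\end{equation}
For $j=1$ this is clear. For $j\ge2$, the function $f_j$ vanishes unless $|f|>\Lambda_{j-1}G_{j-1}$. This happens on at most a proportion $\Lambda_{j-1}^{-p}$ of each dyadic interval of length $2^{-k_{j-1}}$. The mean of $|f_j|^2$ over such an interval is therefore at most $\Lambda_{j-1}^{-p}\Lambda_j^2G_j^2=\Lambda_{j-1}^{4-p}G_j^2\le G_j^2$. This proves \eqref{eq:piece}.

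Fix $(t,\cI)\in\cF$, and put $u=\mu_t^{k_j,\infty}*\Delta_\cI f_j$ and $G_j^*=w_{k_j}*G_j$. Apply Proposition \ref{prop:flat} with $k=k_{j-1}$ and $k'=k_j$. Since $C^m\ell^{-\alpha}=L^{-\alpha+o(1)}$, for large $L$ we get
\[
\Big(\frac1{|R|}\int_R|u|^s\Big)^{1/s}\le e^{-1}L^{-3\alpha/4}\inf_RG_j^*
\]
for each such $R$. Let $E$ equal $|u|$ where $|u|>L^{-3\alpha/4}G_j^*$, and $0$ elsewhere. As $s\ge p$, Chebyshev's inequality on each $R$ gives $\|E\|_p^p\le e^{-s}\|G_j^*\|_p^p\le e^{-s}$.

The function $G_j^*$ is $k_j$-regular, so $G_j^*\ll\mu_t^{k_j,\infty}*G_j^*$. Hence
\[
|\mu_t*\Delta_\cI f_j|\le\mu_t^{0,k_j}*|u|\ll L^{-3\alpha/4}\mu_t*G_j^*+\mu_t^{0,k_j}*E .
\]
We bound the maximum over $\cF$ of the first term by \eqref{eq:apriori}, and that of the second by its $\ell^p$ sum over $\cF$. This gives
\[
\Big\|\max_\cF|\mu_t*\Delta_\cI f_j|\Big\|_p\ll L^{-3\alpha/4}\cC(N)+(\#\cF\,e^{-s})^{1/p}\ll L^{-3\alpha/4}\cC(N).
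\]
Summing over $j$ costs a factor $m\ll\log\log L$.

\smallskip
\emph{The piece $f_*$.} Put $\tilde p=p/\kappa\ge2$. Where $f_*\ne0$ we have $|f|>\Lambda_mG_m$. Since $G_m$ is supported in $[0,1]$,
\[
\int|f_*|^{\tilde p}\le\Lambda_m^{\tilde p-p}\int_{G_m>0}|f|^pG_m^{\tilde p-p}=\Lambda_m^{\tilde p-p}\int G_m^{\tilde p}\le\Lambda_m^{\tilde p-p}.
\]
By Corollary \ref{cor:hyper}(a), $\|\mu_t*\Delta_\cI f_*\|_p\ll\|f_*\|_{\tilde p}\le\Lambda_m^{1-\kappa}$. As $\Lambda_m\ge\exp(\log^4L)$, the sum of these bounds over $\cF$ is $O(L^{-1})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:block}}

It suffices to bound the $L^p(U)$ norm of $x\mapsto\mu_{t(x)}*\Delta_{[L,L']}f(x)$, for an arbitrary measurable function $t(\cdot):U\to[1,2)$. Put
\[
Q=\exp(\log^3L),\qquad b=\lceil3\log_2L\rceil .
\]
Call a dyadic interval $I\subset[1,2)$ \emph{popular} if $|\{x\in U:t(x)\in I\}|\ge1/Q$. There are $O(Q)$ popular intervals of each length. Let $n(x)$ be the largest $n\in[L,L']$ such that the dyadic interval of length $2^{-n-b}$ containing $t(x)$ is popular. Put $n(x)=L-1$ if there is no such $n$. We treat the frequencies above and below $n(x)$ separately.

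\smallskip
\emph{Frequencies above $n(x)$.} Fix $n\in[L,L']$ and apply Proposition \ref{prop:count} to $\Delta_nf$. For $t\in\cT_n$, let
\[
A_t=\{x\in U:\ n(x)<n,\ t\le t(x)<t+2^{-n}\}.
\]
If $x\in A_t$, then $t(x)$ lies in one of at most $2^b$ unpopular intervals, so $|A_t|\le2^b/Q$. By H\"older's inequality, Corollary \ref{cor:hyper}(a) and \eqref{eq:count2},
\[
\sum_{t\in\cT_n}\int_{A_t}(\mu_t'*E_t)^p\le(2^b/Q)^{1-1/\kappa}\sum_{t\in\cT_n}\|\mu_t'*E_t\|_{\kappa p}^p\ll Q^{-c}\exp(C\log^2L)\ll L^{-3p}.
\]
The function $g$ in \eqref{eq:count1} is $n$-regular and has $\|g\|_p\ll1$. So by \eqref{eq:apriori}, the first term in \eqref{eq:count1} contributes $O(L^{-3}\cC(N))$. Summing over $n$, we get
\begin{equation}\label{eq:above}
\big\|\mu_{t(x)}*\Delta_{(n(x),L']}f(x)\big\|_{L^p(U)}\ll L^{-2}\cC(N).
\end{equation}

\emph{Frequencies up to $n(x)$.} Suppose that $n(x)\ge L$. Let $t^*(x)$ be the left endpoint of the popular interval of length $2^{-n(x)-b}$ containing $t(x)$. For $L\le n\le n(x)$, \eqref{eq:bernstein} and \eqref{eq:w} give
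\[
\big|(\mu_{t(x)}-\mu_{t^*(x)})*\Delta_nf(x)\big|\ll2^{-b}\,\mu_{t^*(x)}*w_n*|\Delta_nf|(x).
\]
By \eqref{eq:apriori}, replacing $t(x)$ by $t^*(x)$ in all these terms costs $O(L^{-2}\cC(N))$ in $L^p(U)$.

The pair $(t^*(x),n(x))$ takes $O(LQ)$ values. Cut $[L,L']$ into $L^{o(1)}$ consecutive intervals of at most $\ell$ integers. For each of these intervals $\mathcal J$, apply Lemma \ref{lem:small} to the family of pairs $(t^*(x),\mathcal J\cap[L,n(x)])$. We obtain
\[
\big\|\mu_{t(x)}*\Delta_{[L,n(x)]}f(x)\big\|_{L^p(U)}\ll L^{-2\alpha/3+o(1)}\cC(N)\ll L^{-\alpha/2}\cC(N).
\]
Together with \eqref{eq:above}, this proves the proposition. \qed

\subsection{Conclusion of the proof of Theorem \ref{thm:general}}

We first show that $\cC(N)$ is bounded. Let $L_1$ be a large integer, and let $L$ range over $L_1,2L_1,4L_1,\dots$. For $N\ge L_1$ and $0\le g\in L^p$, the function $F=w_N*g$ has spectrum in $[-2^N,2^N]$. Thus
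\[
F=S_{L_1-1}F+\sum_{L\le N}\Delta_{[L,\min\{2L-1,N\}]}F .
\]
For $t\in[1,2)$ we have $|\mu_t*S_{L_1-1}F|\le C(L_1)\,w*F$. Proposition \ref{prop:block} therefore gives
\[
\cC(N)\le C(L_1)+CL_1^{-\alpha/2}\,\cC(N).
\]
Fix $L_1$ so large that $CL_1^{-\alpha/2}\le1/2$. Since $\cC(N)$ is finite, we conclude that $\cC(N)\ll1$ for all $N\ge L_1$. Hence, for every $L$ as above,
\begin{equation}\label{eq:final}
\Big\|\sup_{1\le t<2}|\mu_t*\Delta_{[L,2L)}f|\Big\|_p\ll L^{-\alpha/2}\|f\|_p .
\end{equation}

We pass to all scales as in \cite{Bourgain}. Let $f\ge0$ be smooth and compactly supported. For $k\in\Z$ and $2^{-k}\le t<2^{1-k}$, write
\[
f=S_{k+L_1-1}f+\sum_L\Delta_{[k+L,k+2L)}f .
\]
The function $|\mu_t*S_{k+L_1-1}f|$ is at most a constant multiple of the Hardy--Littlewood maximal function of $f$. In the term indexed by $L$, we may replace $f$ by $f_{k,L}=\Delta_{[k+L-1,k+2L]}f$. Interpolating between $p=2$ and $p=\infty$ gives $\sum_k\|f_{k,L}\|_p^p\ll L\|f\|_p^p$. Now bound the supremum over $k$ by an $\ell^p$ sum, and use the rescaled form of \eqref{eq:final}. As $p\ge4/\alpha$, we find that
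\[
\|\cM f\|_p\ll\|f\|_p+\sum_LL^{1/p-\alpha/2}\|f\|_p\ll\|f\|_p .
\]

By monotone convergence the bound extends to lower semicontinuous $f\ge0$. If $f\in L^p$ is Borel, then $|f|$ is dominated everywhere by such functions, with norms arbitrarily close to $\|f\|_p$. Moreover $\cM f$ is Lebesgue measurable, since its superlevel sets are projections of Borel sets. This proves Theorem \ref{thm:general}. With Lemma \ref{lem:algebraic}, it also proves Theorem \ref{thm:main}. \qed

\subsection{Proof of Corollaries \ref{cor:diff} and \ref{cor:union}}

Let $\widetilde\cM$ be the maximal operator of the reflection of $\mu$. It is conjugate to $\cM$ by $x\mapsto-x$, so it is bounded on $L^{p_0}$.

Corollary \ref{cor:diff} is local, so we may assume that $f\in L^{p_0}$. For any continuous compactly supported $\phi$, the upper limit in the statement is at most $\widetilde\cM(f-\phi)(x)+|f-\phi|(x)$. The $L^{p_0}$ norm of this function can be made arbitrarily small, so the upper limit vanishes almost everywhere.

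In Corollary \ref{cor:union} we have $\widetilde\cM\one_E=1$ on $A$. Hence $|A|\le\|\widetilde\cM\one_E\|_{p_0}^{p_0}\ll|E|$. \qed

\end{document}
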